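\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}\newcommand{\skw}{\operatorname{skew}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\area}{\operatorname{area}}
\newcommand{\hh}{\hat h}\newcommand{\ov}{\overline}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
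\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the torsion locus of $K_1$-cycles on abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a family of higher Chow cycles in $\CH^g(A,1)$ on an abelian scheme of relative dimension $g$, over a base of any dimension. We prove that if the transcendental part of its normal function is topologically nontrivial, then the locus where $Z$ is torsion, isolated points included, is not Zariski dense. This follows from a relative Bogomolov theorem for a height built from the Beilinson regulator and the residues. For families with large monodromy the bound is uniform in the cycle, so that independent cycles remain independent at every point of a dense Zariski open set.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq 2$. An element of the higher Chow group $\CH^g(A,1)$, a graded piece of $K_1(A)$, is given by curves in $A$ carrying rational functions whose divisors cancel. It is \emph{decomposable} if the functions can be taken constant. Collino \cite{Co} found an indecomposable element on the Jacobian of a very general hyperelliptic curve, and many others are now known, see for instance \cite{CF}. Such results leave out a countable union of subvarieties of the parameter space.

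Let $\cA\to S$ be a polarized abelian scheme of relative dimension $g$ over a smooth irreducible complex quasi-projective variety. Let $V$ be the $\Q$-VHS of weight $-2$ with fibers $H_2(\cA_s,\Q)$, let $V_{\rm alg}$ be its largest subvariation of type $(-1,-1)$, and put $V_{\rm tr}=V/V_{\rm alg}$. A cycle $Z\in \CH^g(\cA,1)$ has an admissible normal function $\nu_Z$, with topological invariant $[\nu_Z]\in H^1(S,V)$. We call $Z$ \emph{transcendental} if the image of $[\nu_Z]$ in $H^1(S,V_{\rm tr})$ is nonzero. When $V_{\rm tr}$ has no isotrivial factor, this says that the transcendental regulator of a very general fiber $Z_s$ has infinite order.

Our first result is the following (see \S\ref{S-general}).

\begin{theorem}\label{thm-tors}
If $Z$ is transcendental, then there is a dense Zariski open subset $U\subset S$ such that $Z_s$ has infinite order in $\CH^g(\cA_s,1)$ for every $s\in U(\C)$.
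\end{theorem}

There is no condition on $\dim S$ or on the period map. The hypothesis cannot be dropped: a family of curves carrying a nonconstant unit $u$ of the base is torsion wherever $u$ is a root of unity.

Kerr and Tayou \cite{KT} proved non-density of the \emph{positive-dimensional} part of the torsion locus for a large class of admissible normal functions, among them those of Ceresa and Collino. They expect the isolated non-special torsion points to be finite in number when they are atypical. For the Ceresa cycle, related results are due to Hain \cite{Ha} and to Gao--Zhang \cite{GZ}, who also bound the height of the torsion points in an open set. Non-density including the isolated points was proved for sections of abelian schemes by Gao--Habegger \cite{GH}. In our setting the intermediate Jacobian is in general not an algebraic group, and we use a different method.

Theorem \ref{thm-tors} follows from a statement about small points. For a cycle $Z$ on a polarized abelian variety over $\Qb$ we define in \S\ref{S-local} a height $\hh(Z)\geq0$, modeled on Kato's heights of mixed motives \cite{Ka}. Its archimedean terms are the Hodge norms of the real Beilinson regulators of $Z$. Its term at a place of good reduction is the norm of the numerical class of the residue of $Z$. It is a seminorm on $\CH^g(A,1)_\R$, and on a curve carrying a constant $u$ it is a multiple of the Weil height of $u$.

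\begin{theorem}\label{thm-bog}
Assume that $S$, $\cA$ and $Z$ are defined over $\Qb$ and that $Z$ is transcendental. Then there are $\epsilon>0$ and a dense Zariski open subset $U\subset S$ such that $\hh(Z_s)\geq\epsilon$ for all $s\in U(\Qb)$.
\end{theorem}

This is the $K_1$ analogue of the relative Bogomolov conjecture \cite{DGH2}, which for sections of abelian schemes is known in cases such as \cite{Ku} and is, as far as we know, open in general. It shows in particular that $Z_s$ is detected by its real regulators and residues for every $s\in U(\Qb)$, in agreement with Beilinson's conjectures \cite{Be}.

We also prove a uniform version, see Theorem \ref{main} for the most general statement. Let $H$ be the connected algebraic monodromy group of $\cA$, and let $h\geq 0$ be an ample Weil height on a compactification of $S$.

\begin{theorem}\label{thm-spec}
Assume that $\cA\to S$ is defined over $\Qb$, that its moduli map is generically finite, and that $H$ is $\Q$-almost simple without compact real factors. Let $Z_1,\dots,Z_n$ be cycles defined over $\Qb$ whose topological invariants are linearly independent in $H^1(S,V/V^H)$. Then there are $\epsilon>0$ and a dense Zariski open subset $U\subset S$ such that
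\[\hh\Big(\sum c_iZ_{i,s}\Big)\geq \epsilon\,(1+h(s))\max_i|c_i|\qquad\text{for all } s\in U(\Qb),\ c\in\R^n .\]
The cycles $Z_{1,s},\dots,Z_{n,s}$ are linearly independent for every $s\in U(\C)$.
\end{theorem}

For sections of an abelian scheme over a curve, Silverman \cite{Si} proved that independence persists outside a set of bounded height; see \cite{BCGT} for recent work over larger bases. In Theorem \ref{thm-spec} no exception at all remains in $U$. We apply this to Collino's cycles in \S\ref{S-collino}.

\begin{remark}
Our proofs use all the places of a number field. They concern the locus where the cycle is torsion, and say nothing about isolated points where only one complex regulator is known to be torsion. They do not apply to the Ceresa cycle, whose normal function has weight $-1$ and no real regulator.
\end{remark}

\subsection{Ideas of the proofs}
The height $\hh$ is a sum of local terms $\lambda_v\geq0$. The main step (\S\ref{S-adelic}) is to show that on every curve in $S$ these are the Green functions of a \emph{nef} adelic divisor. This rests on two identities for degenerating curves, each of which ends in a sum of squares.

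By the variational principle of Szpiro--Ullmo--Zhang \cite{SUZ}, small points should then be distributed according to the curvature of $\lambda_\infty$. They must also accumulate where $\lambda_\infty=0$. For the Weil height on $\mathbb G_m$ these demands are compatible. For a transcendental cycle they are not, because the Higgs field makes $\lambda_\infty$ strictly subharmonic away from its zeros. We make this uniform over all curves with the Ax--Schanuel theorem, used as in \cite{BKU,KT}, and pass from curves to $S$ with theorems of Ikoma \cite{Ik} and Qu--Yin \cite{QY}. Along the way we deduce a height inequality from positivity of curvature, an idea taken from \cite{DGH,GZ}.

\section{Preliminaries on higher cycles and normal functions}

\subsection{Local heights}\label{S-local}
Let $(A,\theta)$ be a polarized abelian variety over an algebraically closed field $K$. A \emph{chain} is a triple $Z=(C,\pi,f)$, where $C$ is a smooth projective curve, possibly disconnected, $\pi\colon C\to A$ is a morphism, and $f\in K(C)^\times\otimes\R$. It is a \emph{cycle} if $\pi_*\dv f=0$. The group $\CH^g(A,1)_\R$ consists of the push-forwards of cycles to $A$, modulo tame symbols on surfaces in $A$. The points of $\dv f$ are the \emph{marked points}.

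We also write $\pi\colon \mathrm{Jac}(C)\to A$ for the induced homomorphism, and $\pi^\dagger$ for its adjoint. Fix a complete intersection curve $(C^0,\pi^0)$ for a multiple of $\theta$, so that $\pi^0\pi^{0\dagger}$ is a scalar $\kappa>0$.

Suppose that $K$ is complete for an absolute value, and put $\varphi=-\log|f|$. The next constructions depend on $f$ only through $\varphi$. We may thus apply them to $(C^0,\pi^0)$ with $\varphi=1/\kappa$, which we call the \emph{unit chain}.

If $K=\C$, consider the hermitian form
\[(\omega,\omega')\longmapsto \frac{i}{4\pi}\int_C\varphi\;\pi^*\omega\wedge\ov{\pi^*\omega'}\]
on $H^0(A,\Omega^1)$. For the unit chain it is the Hodge metric of $\theta$. Using this metric, we view the form attached to $Z$ as a self-adjoint operator $\delta(Z)$.

If $K$ is non-archimedean, let $A^{\rm an}=G^{\rm an}/\Pi$ be the Raynaud uniformization \cite{BL,FC}. Here $G$ is an extension of an abelian variety with good reduction $B$ by a torus with character group $X$. Put $N=X^\vee$, and let $\tau\colon G(K)\to N_\R$ be the tropicalization. The polarization gives a positive definite form $\beta\colon X_\R\to N_\R$, and $\tau(\Pi)=\beta(X')$, where $X'\subset X$ is the image of $\Pi$ under $\theta$.

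Let $\Gamma$ be the dual graph of a semistable model of the marked curve $C$. A vertex $\xi$ has a component $C_\xi$, a homomorphism $\pi_\xi\colon\mathrm{Jac}(C_\xi)\to B$ and a value $\varphi_\xi$ of $\varphi$. An oriented edge $e$ has a length $\ell_e$, and along it $\tau\circ\pi$ and $\varphi$ are affine, with slopes $s_e\in N$ and $n_e\in\R$. For an affine function on $e$, a bar denotes its mean and $\Delta$ its increment. We set
\begin{equation}\label{eq-delta}
\delta_B=\sum_\xi\varphi_\xi\,\pi_\xi\pi_\xi^\dagger,\qquad \delta_X=\sum_e\ell_e\,\bar\varphi_e\; s_e\otimes s_e,\qquad \delta(Z)=(\delta_B,\ \beta^{-1}\delta_X).
\end{equation}
This is a pair of self-adjoint endomorphisms of $B$ and of $X_\R$. We normalize the trace on $\mathrm{End}(B)_\R$ by $\tr(1)=\dim B$.

In both cases $\delta(Z)$ depends linearly on $Z$ and lies in a space on which $\langle a,b\rangle=\tr(ab)$ is positive definite. We will use two standard facts \cite{BR,Gu}.
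\begin{itemize}
\item[(F1)] In the non-archimedean case, the map $X\to H_1(\Gamma,\Z)$ induced by $\pi$ is $\chi\mapsto\sum\chi(s_e)e$. It is adjoint to the map induced by $\pi^\dagger$, for $\beta$ and the length form. In particular $\sum s_e=0$ over the edges leaving any vertex, and the unit chain has $\delta_B=1$ and $\delta_X=\beta$.
\item[(F2)] If $\alpha\in\mathrm{End}(A)_\R$ is self-adjoint and $\ov L_\alpha$ is the corresponding symmetric $\R$-line bundle with its canonical metric, then $\langle\delta(Z),\alpha\rangle=\int_{C^{\rm an}}\varphi\,c_1(\pi^*\ov L_\alpha)$.
\end{itemize}

\begin{lemma}
For cycles over $\Qb$ and any place of $\Qb$, $\delta(Z)$ depends only on the class of $Z$ in $\CH^g(A,1)_\R$.
\end{lemma}
\begin{proof}
Over $\C$, $\delta(Z)$ is a fixed nonzero multiple of the real regulator of $Z$ \cite{Be}. Consider a finite place. By the projection formula, $\delta$ is compatible with norms along finite maps of curves. So by \cite{dJ} it suffices to treat the tame symbol $(C,\pi,f)$ of $\{u,u'\}$ on a surface $W\to A$, where $(W,C)$ has a strictly semistable model. Let $W_j$ be the components of the special fiber, and give the uniformizer valuation $1$.

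The Gersten complex of the model shows that $\sum\varphi_\xi C_\xi$ is a sum of principal divisors on the $W_j$. Hence $\sum\varphi_\xi\,(M\cdot C_\xi)=0$ for every collection $M$ of classes $M_j\in\mathrm{Pic}(W_j)_\R$ having equal degrees on the double curves.

The uniformization gives maps $W_j\to B$ which agree up to translation on the double curves. Pulling back line bundles from $B$, we get $\delta_B=0$. It also attaches a slope $s_E\in N$ to each double curve $E\subset W_j$. These slopes change sign with the side of $E$ and sum to zero around each triple point. The divisor $\sum_{E\subset W_j}\chi(s_E)E$ comes from $\mathrm{Pic}^0(B)$, so it is numerically trivial.

For a quadratic form $Q$ on $N_\R$ put $M_j=\frac12\sum_{E\subset W_j} Q(s_E)E$. Let $E\subset W_j\cap W_k$ have slope $s$ and self-intersections $a_j,a_k$, and let $s_1,\dots,s_t$ be the slopes of the other double curves of $W_j$ at the triple points of $E$. Then $a_js+\sum s_i=0$ and $a_j+a_k+t=0$, so that
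\[2M_k\cdot E=a_kQ(s)+\sum Q(s_i-s)=a_jQ(s)+\sum Q(s_i)=2M_j\cdot E .\]
Therefore $\sum_e\bar\varphi_eQ(s_e)=0$ for all $Q$, that is, $\delta_X=0$.
\end{proof}

\begin{definition}
The \emph{local height} of a cycle $Z$ is $\lambda(Z)=\|\delta(Z)\|$. If $Z$ is defined over a number field $k$, its \emph{height} is $\hh(Z)=\sum_v\frac{[k_v:\Q_v]}{[k:\Q]}\lambda_v(Z)$.
\end{definition}

\subsection{Non-degenerate normal functions}\label{S-nf}
Let $Z_1,\dots,Z_n\in\CH^g(\cA,1)$ and $Z=\sum c_iZ_i$ with $c\in\R^n$. The $\nu_{Z_i}$ define an admissible extension of $\Q(0)$ by $V^n$. The words ``Hodge generic'' refer to this extension; the other points lie in a countable union of proper algebraic subvarieties \cite{BPS}. Pushing out along $c\colon V_\R^n\to V_\R$ gives the extension
\[0\to V_\R\to\cE\to\R(0)\to0\]
of class $[\nu_Z]$. For a smooth irreducible variety $W\to S$, let $U_W\subset V^n_\R$ be the unipotent radical of the real algebraic monodromy group over $W$. The monodromy of $V$ is reductive, so for a sub-local system $V'\subset V_\R$,
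\begin{equation}\label{eq-U}
[\nu_Z]=0\text{ in }H^1(W,V_\R/V')\iff c(U_W)\subset V'.
\end{equation}
If $W$ passes through a Hodge generic point, its connected monodromy group is normal in the generic Mumford--Tate group \cite{An}.

Let $V_u\subset V_\R$ be the largest subspace of type $(-1,-1)$ which is stable under the generic Mumford--Tate group. It is a sum of isotypic components, and the intersection of its Galois conjugates is spanned by $V_{\rm alg}$. So a \emph{rational} cohomology class vanishes modulo $V_u$ if and only if it vanishes modulo $V_{\rm alg}$.

\begin{definition}
We say that $Z$ is \emph{non-degenerate} if a very general point of $S$ lies on no curve whose normalization $T$ satisfies $[\nu_Z]=0$ in $H^1(T,V_\R/V_u)$.
\end{definition}

This property is insensitive to generically finite dominant base change.

\begin{lemma}\label{lem-nondeg}
In the situation of Theorem \ref{thm-spec}, $Z$ is non-degenerate for every $c\neq0$.
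\end{lemma}
\begin{proof}
As $H$ has no compact factor, $V_u\subset V^H_\R$. Let $T$ be a curve through a very general point. Its connected monodromy group maps to a nontrivial normal subgroup of $H$, hence onto $H$. By normality $U_T\supset[H,U_S]$. If $c(U_T)\subset V_u$, it follows that $c(U_S)\subset V_\R^H$. By \eqref{eq-U} this contradicts the independence of the $[\nu_{Z_i}]$.
\end{proof}

\section{The height as an adelic divisor}\label{S-adelic}

In this section $S$, $\cA$ and $Z\in\CH^g(\cA,1)_\R$ are defined over a number field. We regard $S$ as a variety over $\Q$, so that $S(\C)$ has one component for each embedding of its field of constants. We write $dd^c=\frac i\pi\partial\bar\partial$.

\subsection{Degenerations}\label{S-deg}
After a generically finite base change and shrinking, we may assume the following, by \cite{dJ,FC}. There is a regular projective scheme $\cS$ over $\Z$ with a strict normal crossings divisor $\cY=\sum\cY_j$ such that $S=(\cS\setminus\cY)_\Q$. The scheme $\cA$ extends to a semi-abelian scheme. The cycle $Z$ is a family $(C,\pi,f)$, and the marked curve $C$ and the curve $C^0$ extend to split semistable curves, smooth outside $\cY$. The divisor of $f$ lies on the marked sections and above $\cY$. The homomorphisms $\pi$ and $\pi^\dagger$ then extend to the semi-abelian models.

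Consider a stratum of $\cY$, cut out locally by $q_j=0$ for $j\in J$. The data $\Gamma$, $X$, $s_e$, $n_e$ and the traces of products of the $\pi_\xi\pi_\xi^\dagger$ are constant along it. The node $e$ has an equation $zz'=(\text{unit})\cdot(\text{monomial in }q)$, and along $C_\xi$ we have $f=(\text{monomial in }q)\cdot f_\xi$. Hence $\ell_e$, $\varphi_\xi$ and $\beta$ are linear functions of $m=(-\log|q_j|)_{j\in J}$. Formula \eqref{eq-delta} now defines $\delta(m)$ for all $m\in\R_{>0}^J$, and we put $\sigma(m)=\|\delta(m)\|$. This is a function on the cone complex of $\cY$, homogeneous of degree one. At every finite place,
\begin{equation}\label{eq-sigma}
\lambda(Z_x)=\sigma(m(x)).
\end{equation}

When $\dim S=1$ we need more notation. Let $E$ be a horizontal or vertical component of $\cY$, with uniformizer $q$. Its function field $F$ is a global field. Let $\Gamma,B,X,\beta$ be the data for the valuation $\mathrm{ord}_E$, and let $\rho=(\rho_B,R)$ be the value of $\delta$ for this valuation. The $C_\xi$ are curves over $F$, with a node $z_e\in C_\xi(F)$ for each edge $e$ leaving $\xi$. For $\chi\in X_\R$ we have divisors of degree zero
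\[D_\xi(\chi)=\sum_{e\text{ leaving }\xi}\chi(s_e)\,z_e .\]
For a place $w$ of $F$, let $[\ ,\ ]_w$ be the local N\'eron pairing on such divisors, regularized by fixed local parameters at the $z_e$. Thus $[D,D]_w$ is the finite part of the Dirichlet energy of the N\'eron function of $D$. Sums over $w$ are weighted as in the product formula, and $\sum_w[\ ,\ ]_w$ is \emph{minus} the N\'eron--Tate pairing; compare \cite{BdJS}.

We say that $x$ \emph{approaches $E$ along $w$} if, after rescaling the absolute value when it is non-archimedean, $|q(x)|\to0$ and $|u(x)|\to|u|_w$ for every unit $u$ of $\mathcal O_{\cS,E}$.

\begin{lemma}\label{lem-asymp}
\textup{(i)} The function $\sigma$ is continuous. On $S(\C)$ we have $\lambda(Z_x)=\sigma(m(x))+o(|m(x)|)$ as $x$ tends to the boundary.

\textup{(ii)} Let $\dim S=1$, let $x$ approach $E$ along $w$, and put $y=-\log|q(x)|$. Then $\lambda(Z_x)=\|y\rho+\rho_w\|+o(1)$ for a vector $\rho_w$ in a Euclidean space containing $\rho$, and
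\begin{equation}\label{eq-bw}
\langle\rho,\rho_w\rangle=-\sum_\xi\int\log|f_\xi|_w\,c_1(\pi_\xi^*\ov L_{\rho_B})_w+\tr\big(R\,\beta^{-1}(\varepsilon_w-\varepsilon^0_wR)\big).
\end{equation}
Here $\varepsilon_w$ is a bilinear form on $X_\R$, and $\varepsilon_w(\chi,\chi')$ differs from $\sum_\xi\varphi_\xi[D_\xi(\chi),D_\xi(\chi')]_w$ by $\log|u|_w$ for some $u\in F^\times\otimes\R$ independent of $w$. The form $\varepsilon^0_w$ is the same for the unit chain.
\end{lemma}
\begin{proof}
Fix a stratum with index set $J$, graph $\Gamma$, and data $B,X$. Over $\C$, let $x$ tend to a point of the open stratum and put $r=1$. At a finite place, let $x$ reduce to a point of its closure and put $r=\sum_{j\notin J}m_j$. Write $m_J=(m_j)_{j\in J}$ and $y=\sum_{j\in J} m_j$.

The curve $C_x$, or its skeleton, is a union of \emph{necks} indexed by the edges of $\Gamma$ and \emph{bodies} indexed by the vertices. The neck $e$ has length $\ell_e(m_J)+O(r)$, and $\varphi$ is affine on it. On the body $\xi$ we have $\varphi=\varphi_\xi(m_J)-\log|f_\xi|$. Over $\C$, such statements hold up to a positive power of $\max_J|q_j|$ on the bodies, and up to $O(|z|+|z'|)$ on the necks.

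We split the space on which $\delta(Z_x)$ acts into two orthogonal blocks. Over $\C$, the first block consists of the forms with no periods on the vanishing cycles. They converge to the forms on $B$. The second is spanned by the forms $\omega_\chi$, $\chi\in X_\R$, orthogonal to these and with periods $2\pi i\chi$ on the vanishing cycles. By the bilinear relations, $\omega_\chi$ is characterized by these periods and by having imaginary periods on all monodromy invariant cycles. So it extends smoothly across the stratum, and its real part is exact on each body.

At a finite place, let $B_x,X_x$ be the data of $\cA_x$, and let $X_B$ be the kernel of $X_x\to X$. The first block consists of $B_x$ and $X_B$. The second is the orthogonal complement of $X_B$, identified with $X_\R$. The map induced by $\pi^\dagger$ sends the cycles supported on a body into $X_B$. By (F1), the flow attached to an element of the second block is orthogonal to these cycles, so it is a gradient on each body.

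In both cases, an element $\chi$ of the second block flows through the neck $e$ at rate $\chi(s_e)$, and on the body $\xi$ it is the gradient of the N\'eron function of $D_\xi(\chi)$. The first block has no flow through the necks. We obtain the following.
\begin{itemize}
\item On the first block, $\delta(Z_x)$ is $\delta_B(m_J)$ plus the operator attached to the functions $-\log|f_\xi|$ on the bodies, which is $O(r)$.
\item On each body the two blocks are orthogonal. So the constants $\varphi_\xi(m_J)$ do not contribute to the off-diagonal block, whose norm is $O(r)$.
\item On the second block, the form defining $\delta(Z_x)$ is
\[\sum_e\chi(s_e)\chi'(s_e)\int_{\text{neck }e}\varphi\;+\;\sum_\xi\varphi_\xi(m_J)\,[D_\xi(\chi),D_\xi(\chi')]\;+\;O(r^2),\]
which is $\delta_X(m_J)+O(yr)$. For the unit chain we get $\beta(m_J)+O(r)$.
\end{itemize}
Now $\beta(m_J)$ is bounded below by a multiple of $\min_Jm_j$, and $\sigma(m_J)=O(y)$. Hence $\lambda(Z_x)=\sigma(m_J)+o(y)$ when $r=o(\min_Jm_j)$. At finite places this is the continuity of $\sigma$ at the face $J$. Over $\C$ it gives the rest of (i), since any sequence tending to the boundary has a subsequence converging to a point of some open stratum.

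In (ii) the bodies are fixed. The length of a neck is $y\ell_e$ plus a constant, and the values of $\varphi$ at its ends are $y\varphi_\xi$ plus constants. These constants are $-\log|\cdot|_w$ of the unit in the equation of the node and of the leading coefficients of the $f_\xi$ at the nodes, none of which depends on $w$. So on the second block the two forms are $y^2\beta R+y\varepsilon_w+O(1)$ and $y\beta+\varepsilon_w^0+o(1)$. Their quotient is $yR+\beta^{-1}(\varepsilon_w-\varepsilon_w^0R)+o(1)$. The off-diagonal entries are bounded, so they are $O(y^{-1/2})$ in orthonormal bases. The first block converges after subtracting $y\rho_B$, and (F2) for $B$ gives its contribution to \eqref{eq-bw}.
\end{proof}

Equip $\cY$ with a Green function $y_\infty\geq1$ of smooth type, and let $y_v$ be its local height at $v$.

\begin{corollary}\label{cor-approx}
For every $\epsilon>0$ there is an arithmetic $\Q$-divisor $\ov D_\epsilon$ of smooth type on a blow-up of $\cS$ along the boundary whose local heights on $S$ lie between $\lambda_v$ and $\lambda_v+\epsilon y_v$ at every place $v$. In particular $\hh(Z_x)=O(1+h(x))$.
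\end{corollary}
\begin{proof}
Approximate the continuous function $\sigma$ from above by a rational piecewise linear function. The latter defines a $\Q$-Cartier divisor on a toroidal blow-up, which has the required property at finite places by \eqref{eq-sigma}. By Lemma \ref{lem-asymp}(i), any Green function for it has the required property outside a compact subset of $S(\C)$, and we modify it on that subset.
\end{proof}

\subsection{Two sums of squares}

\begin{lemma}\label{lem-convex}
The function $\sigma$ is convex on each cone.
\end{lemma}
\begin{proof}
Identify two vertices of $\Gamma$ whenever they carry marked sections with the same image in $\cA$. For a loop in the resulting graph, $\sum\ell_e(m)s_e$ lies in $\beta(m)X'$ for all rational $m$. By continuity it equals $\beta(m)\gamma$ for a fixed $\gamma$. Using a spanning forest, we find positions $\tau_\xi(m)\in N_\R$, linear in $m$ and equal on identified vertices, and constants $\gamma_e\in X$ such that
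\[\tau_\xi+\ell_es_e=\tau_{\zeta}+\beta\gamma_e\qquad\text{for each edge $e$ from $\xi$ to $\zeta$.}\]
Take two vectors $m,m'$, and mark by a prime the value of a linear function at $m'$. Along $e$, let $\tau$ run from $\tau_\xi$ to $\tau_\xi+\ell_es_e$, and consider
\[\Psi_e=\varphi'\,\tau\otimes s_e+\varphi\,s_e\otimes\tau'-n_e\,\tau\otimes\tau' .\]
Since $\Delta\varphi=n_e\ell_e$ and $\Delta\tau=\ell_es_e$, we find $\Delta\Psi_e=(\ell_e\bar\varphi'_e+\ell'_e\bar\varphi_e)\,s_e\otimes s_e$.

We sum over $e$ and collect terms by vertices. Over the edges leaving $\xi$ we have $\sum s_e=0$, while $-\sum n_e$ is the degree of the part of $\dv f$ on $C_\xi$. As $Z$ is a cycle, all terms cancel except those containing some $\gamma_e$. Put
\[\Phi=\sum_e\gamma_e\otimes\big(\varphi_\zeta s_e-n_e\tau_\zeta-\tfrac12n_e\beta\gamma_e\big),\]
a matrix depending linearly on $m$. What remains is
\[\sum_e(\ell_e\bar\varphi'_e+\ell'_e\bar\varphi_e)\,s_e\otimes s_e=\beta\Phi'+{}^t(\beta'\Phi).\]
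Taking $m=m'$, and then taking skew parts, gives
\[\delta_X=\sym(\beta\Phi),\qquad \skw(\beta\Phi')=\skw(\beta'\Phi).\]

Both identities survive if we subtract from $\Phi$ a constant skew matrix times $\beta$. Fix $m$ and a basis with $\beta(m)=1$. We may then assume that $\Phi(m)=R$ is symmetric, so that $\Phi'=P+K$ with $P$ symmetric and $K=\frac12[\beta',R]$. At $m+tm'$,
\[\beta^{-1/2}\delta_X\beta^{-1/2}=\sym(\beta^{1/2}\Phi\beta^{-1/2})=R+tP+\tfrac34t^2[\beta',K]+O(t^3).\]
We have $\tr(R[\beta',K])=-2\tr K^2=2\|K\|^2$, and $\delta_B$ is linear in $m$. Hence
\[\sigma(m+tm')^2=\|\delta_B+t\delta_B'\|^2+\|R+tP\|^2+3t^2\|K\|^2+O(t^3).\]
So $\sigma$ has nonnegative second derivative wherever it is positive. Being continuous and nonnegative, it is convex.
\end{proof}

\begin{lemma}\label{lem-NT}
In the situation of Lemma \ref{lem-asymp}\textup{(ii)}, $\sum_w\langle\rho,\rho_w\rangle\geq0$.
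\end{lemma}
\begin{proof}
Let $(\ ,\ )$ be the N\'eron--Tate pairing on $B(\ov F)_\R$. We extend it to linear maps $X_\R\to B(\ov F)_\R$ by summing over a $\beta$-orthonormal basis. The extension class of the semi-abelian fiber over $F$ gives such a map $a$. By functoriality for $\pi$, the class of $D_\xi(\chi)$ is $\pi_\xi^\dagger a(\chi)$. We will show that
\begin{equation}\label{eq-square}
\sum_w\langle\rho,\rho_w\rangle=(P,P),\qquad P=aR-\rho_Ba .
\end{equation}

By the product formula, $\sum_w\varepsilon_w(\chi,\chi')=-(a\chi,\rho_Ba\chi')$ and $\sum_w\varepsilon^0_w(\chi,\chi')=-(a\chi,a\chi')$. So the second terms in \eqref{eq-bw} add up to $(aR,P)$.

For the first terms we use the uniformization for $\mathrm{ord}_E$. Let $\mathrm{red}\colon G(K)\to B(\ov F)$ be the reduction, and let $a'\colon N_\R\to B(\ov F)_\R$ be the linear map with $a'\tau=\mathrm{red}$ on $\Pi$. Then $p=\mathrm{red}-a'\tau$ is a homomorphism on $A(K)$. The function $p\circ\pi$ is given on each $C_\xi$ by a map $p_\xi$ which induces $\pi_\xi$ on divisors of degree zero. Along an edge $e$ it is affine, joins the values at the two branches of the node, and has $\Delta p=-\ell_ea'(s_e)$.

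Collecting terms by vertices,
\[\sum_e\chi(s_e)\,\Delta(\varphi p)=-\sum_\xi\varphi_\xi\,\pi_\xi D_\xi(\chi)=-\rho_Ba\chi .\]
Since $\Delta(\varphi p)=\Delta\varphi\,\bar p+\bar\varphi\,\Delta p$, this reads
$\sum_e\chi(s_e)\,\Delta\varphi_e\,\bar p_e=a'\beta R\chi-\rho_Ba\chi$.
For the unit chain the left side vanishes, so $a'\beta=a$. For $Z$ we therefore get
\begin{equation}\label{eq-P}
\sum_e\chi(s_e)\,\Delta\varphi_e\,\bar p_e=P\chi .
\end{equation}

The canonical height of $L_{\rho_B}$ is $Q(p)=\frac12(p,\rho_Bp)$. The arithmetic divisor of $f_\xi$ has intersection number zero with $\pi_\xi^*\ov L_{\rho_B}$. So by \cite{CT} the first terms in \eqref{eq-bw} add up to $-\sum_\xi\sum_z\mathrm{ord}_z(f_\xi)\,Q(p_\xi(z))$. Translating $p_\xi$ does not affect this, as $\dv f_\xi$ is principal. The marked points cancel, because $Z$ is a cycle and $p$ is a function on $A(K)$. At the node $z_e$ the order of $f_\xi$ is $n_e$. Using \eqref{eq-P}, the sum is
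\[\sum_en_e\,\Delta Q(p)=\sum_en_e(\Delta p,\rho_B\bar p_e)=-\sum_e\Delta\varphi_e\,(a\beta^{-1}s_e,\rho_B\bar p_e)=-(\rho_Ba,P).\]
This proves \eqref{eq-square}.
\end{proof}

\subsection{Nefness on curves}
Intersection numbers of adelic divisors are taken over $\Z$.

\begin{proposition}\label{prop-nef}
Let $\dim S=1$. The functions $\lambda_v(x)=\lambda_v(Z_x)$ are the Green functions of an effective adelic $\R$-divisor $\ov D$ on $\cS_\Q$ with continuous semipositive metrics, and
\[\ov D^2\geq\int_{S(\C)}\lambda\,dd^c\lambda .\]
If $\deg D=0$, then every $\lambda_v$ is locally constant and $\hh(Z_x)$ is constant.
\end{proposition}
\begin{proof}
Let $D=\sum\|\rho\|\,E_\Q$, summed over the horizontal components $E$ of $\cY$. By Lemma \ref{lem-asymp}(ii), $\lambda-\|\rho\|y$ extends continuously across $E_\Q$ at each place $w$. Its value there is $\langle\rho,\rho_w\rangle/\|\rho\|$ if $\rho\ne0$. By \eqref{eq-sigma}, $\lambda_v$ is the model function of $D$ for almost all $v$. So $\ov D$ is an adelic divisor with continuous metrics, and by Lemma \ref{lem-NT} every point in the support of $D$ has nonnegative height.

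Over $\C$, $\lambda$ is subharmonic by \eqref{eq-levi} below. At a finite place, $\lambda$ factors through the retraction to the skeleton of $(\cS,\cY)$, and it is convex on the edges by Lemma \ref{lem-convex}. Consider the vertex of a vertical component $E$. If $\rho=0$, then $\lambda$ has a minimum there. Otherwise, by Lemma \ref{lem-asymp}(ii) and homogeneity, the outgoing slope of $\lambda-\|\rho\|y$ in a direction above $w$ is $\langle\rho,\rho_w\rangle/\|\rho\|$, computed for $\mathrm{ord}_w$. The slopes of $y$ sum to zero. By Lemma \ref{lem-NT} those of $\lambda$ have a nonnegative sum. Thus the curvature $\mu_v$ is a positive measure for every $v$.

By \cite{CT}, $\ov D^2$ is the height of $D$ plus $\sum_v\int\lambda_v\,d\mu_v$, and all these terms are nonnegative. If $\deg D=0$, then each $\lambda_v$ is subharmonic on a complete curve, hence constant on its connected components.
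\end{proof}

\section{Small points of higher normal functions}

\subsection{The main theorem}
We keep the assumption that everything is defined over $\Qb\subset\C$, and put $d=\dim S\geq1$.

\begin{theorem}\label{main}
Let $\Lambda\subset\CH^g(\cA,1)_\R$ be a finite-dimensional subspace, equipped with a norm, all of whose nonzero elements are non-degenerate. Then there are $\epsilon>0$ and a dense Zariski open subset $U\subset S$ such that
\[\hh(Z_s)\geq\epsilon\,\|Z\|\,(1+h(s))\qquad\text{for all }Z\in\Lambda,\ s\in U(\Qb).\]
\end{theorem}

The statement is insensitive to generically finite base change, so we place ourselves in the setting of \S\ref{S-deg}. Until the last step of the proof we fix one nonzero $Z\in\Lambda$.

\subsection{The curvature of the real regulator}
We have $V_\C=F^0V\oplus V_\R\oplus iV^{-1,-1}_\R$. So at each point there are a unique real lift $e\in\cE_\R$ of $1$ and a unique $\delta\in V_\R^{-1,-1}$ with $e+i\delta\in F^0\cE$. The vector $\delta$ is the real regulator, and $\lambda=\|\delta\|$ for a suitable multiple of the Hodge metric.

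Along a holomorphic disc with coordinate $z$, write $\nabla_z=\partial+\vartheta$ and $\nabla_{\bar z}=\bar\partial+\bar\vartheta$, where $\vartheta$ is the Higgs field and $\bar\vartheta$ is its adjoint. Holomorphy and Griffiths transversality give $\nabla_{\bar z}(e+i\delta)\in F^0V$ and $\nabla_z(e+i\delta)\in F^{-1}V$. Since $e$ and $\delta$ are real, this means that
\begin{equation}\label{eq-de}
\nabla_ze=i(\partial\delta-\vartheta\delta).
\end{equation}
The $(-1,-1)$ part of $\nabla_{\bar z}\nabla_ze=\nabla_z\nabla_{\bar z}e$ is then $(\partial\bar\partial+\bar\partial\partial)\delta=(\vartheta\bar\vartheta+\bar\vartheta\vartheta)\delta$. Pairing with $\delta$, we obtain
\begin{equation}\label{eq-levi}
(\lambda^2)_{z\bar z}=2\|\nabla_z\delta\|^2,\qquad\text{and}\qquad \lambda_{z\bar z}=\lambda\,\|\nabla_z(\delta/\lambda)\|^2\quad\text{where }\lambda>0 .
\end{equation}
In particular $\lambda$ is plurisubharmonic. This computation holds for any $Z$.

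Trivialize the local systems near a point $x$. We call $x$ \emph{rigid} if for every $u\in V_\R\cap F^{-1}_x$, including $u=0$, the point $x$ is isolated in the complex analytic set
\[L(x,u)=\{x' :\ u\in F^{-1}_{x'},\ \ e(x)\in F^0_{x'}+\C u\}.\]
Only $u=0$ and unit vectors $u$ matter, so the rigid points form an open set by semicontinuity of fiber dimension.

\begin{lemma}\label{lem-rigid}
A very general point is rigid.
\end{lemma}
\begin{proof}
Let $x$ be Hodge generic, put $e=e(x)$, and suppose that $L(x,u)$ has a positive-dimensional branch at $x$. Let $W$ be a resolution of its Zariski closure, and let $L$ be a Zariski dense component of the preimage of $L(x,u)$ in $W$. Put $U'=c(U_W)_\C$. We claim that $U'\subset F^{-1}$. Since $U'$ is real and stable under the generic Mumford--Tate group, this gives $c(U_W)\subset V_u$. By \eqref{eq-U} and non-degeneracy, $x$ is then not very general.

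Let $\check D$ be the orbit of the Hodge filtration under the complex monodromy group of $W$, and let $\Sigma\subset\check D$ be the Zariski closure of the period image of $L$. The mixed Ax--Schanuel theorem \cite{Ch,GK} says that
\[\dim W-\dim L\geq\operatorname{codim}_{\check D}\Sigma .\]
Let $k$ be the dimension of the image of $U'$ in $V_\C/(F^0+\C u)$. As $u$ and $U'$ are real and $V$ has negative weight, $k$ is constant on a Zariski open set containing all period points. There the condition $e\in F^0+\C u$ has codimension $k$ in each $U_W(\C)$-orbit which it meets. So the closure $\Sigma_1$ of $U_W(\C)\cdot\Sigma$ has dimension at least $\dim\Sigma+k$. Hence a component $W_1\supset L$ of the preimage of $\Sigma_1$ has dimension at least $\dim L+k$. On $W_1$ we have $u\in F^{-1}$ and $e\in U'+F^0+\C u$.

The analytic set $I=\{(x',v)\in W_1\times U':\ e+v\in F^0_{x'}+\C u\}$ is an affine bundle over $W_1$, of dimension at least $\dim L+\dim U'$. Its fiber over $v=0$ has $L$ as a component. Therefore $I\to U'$ is a submersion somewhere. Differentiating the defining condition and using Griffiths transversality gives $dv\in F^{-1}$. This proves the claim.
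\end{proof}

Fix a hermitian metric on $S(\C)$. By a \emph{curve} $T$ we mean a finite cover of an irreducible curve in $S$, chosen as in \S\ref{S-deg}. It carries the divisor $\ov D_T$ of Proposition \ref{prop-nef}. Let $\area_T(K)$ be the area of the part of $T(\C)$ above a set $K$, and put $I_T=\int_{T(\C)}\lambda\,dd^c\lambda$.

\begin{lemma}\label{lem-area}
Let $K$ be a compact set of rigid points and let $\eta>0$. There is a constant $M$ such that $\area_T(K)\leq M\,I_T+\eta\deg D_T$ for every curve $T$.
\end{lemma}
\begin{proof}
Let $b$ be a smooth map from a neighborhood of $x$ to a Euclidean space, with $x$ isolated in its fiber. On a small ball around $x$, a suitable function $\chi$ of $b$ has compact support and equals $1$ near $x$. Let $\omega=dd^c|z|^2$ in local coordinates. By Stokes and Cauchy--Schwarz,
\[\int_T\chi^2\omega=-2\int_T\chi\,d\chi\wedge d^c|z|^2\ll\Big(\int_T\chi^2\omega\Big)^{1/2}\Big(\int_Td\chi\wedge d^c\chi\Big)^{1/2}.\]
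So the area of $T$ near $x$ is at most a constant times the energy of $b$ on the part of $T$ in the ball, uniformly in $T$.

We apply this to two maps at a rigid point $x$. The fiber of each lies in $L(x,\delta(x))$. The first is $b=(\delta,e)$. By \eqref{eq-de} and \eqref{eq-levi} its energy density is $O(dd^c\lambda^2)$. For the second, assume $\lambda(x)>0$, put $u=\delta/\lambda$, and let $b$ consist of $u$ and of $e$ modulo $\R u$. By \eqref{eq-de}, $\nabla_ze\equiv i\lambda(\partial u-\vartheta u)$ modulo $\C u$, so its energy density is $O(\lambda\,dd^c\lambda)$.

Let $K'$ be a compact neighborhood of $K$ consisting of rigid points. The first map gives a constant $M_0$ with
\[\area_T(K)\leq M_0\Big(I_T+\int_{T\cap K'}d\lambda\wedge d^c\lambda\Big).\]
Put $\eta'=\eta/M_0$. The part of the last integral where $\lambda\geq\eta'$ is bounded by a multiple of the area there, which is $O(I_T)$ by the second map. The part where $\lambda<\eta'$ is at most
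\[\int_{T\cap\{\lambda<\eta'\}}d\lambda\wedge d^c\lambda=\int_T\max(\eta'-\lambda,0)\,dd^c\lambda\leq\eta'\deg D_T.\qedhere\]
\end{proof}

\subsection{Proof of the main theorem}
We need three more lemmas.

\begin{lemma}\label{lem-ht}
There are $\epsilon,M>0$ such that $\hh(Z_s)\geq\epsilon h(s)-M$ on a dense Zariski open set.
\end{lemma}
\begin{proof}
The function $\phi=(1+\lambda^2)^{1/2}$ is smooth, and $dd^c\phi\geq dd^c\lambda^2/(2\phi^3)$ by \eqref{eq-levi}. The map $(\delta,e)$ has discrete fibers on the rigid set, so it is an immersion at some point. There $dd^c\lambda^2$ is positive definite. Hence $v_0=\int(dd^c\phi)^d>0$.

Since $\phi\leq\lambda+1$, it defines a singular semipositive metric on each divisor $D_\epsilon$ of Corollary \ref{cor-approx}. By \cite[Theorem 1.2]{Bo}, $\vol(D_\epsilon)\geq v_0$. Choose a very ample divisor $L$ on $\cS_\Q$ such that $L-\cY$ and all $L-D_\epsilon$ with $\epsilon\leq1$ are linearly equivalent to effective divisors. Restricting sections to general members of $|L|$ gives $\vol(D_\epsilon-tL)\geq v_0-d\,t\,L^d$. So $D_\epsilon-tL$ is big for some $t>0$ independent of $\epsilon$. On a dense open set,
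\[t\,h_L\leq h_{\ov D_\epsilon}+O(1)\leq\hh+\epsilon h_L+O(1),\]
and we take $\epsilon<t$.
\end{proof}

A sequence in $S(\Qb)$ is \emph{generic} if every proper closed subset contains only finitely many of its terms.

\begin{lemma}\label{lem-measure}
Let $\mu$ be a weak limit on $\cS(\C)$ of the normalized Galois orbits of a generic sequence of bounded height. Then $\mu(W)=0$ for every complex subvariety $W$ of dimension $<d$.
\end{lemma}
\begin{proof}
Let $\ov L$ be an ample hermitian line bundle on $\cS$, for which the heights are at most $M$. By the product formula and upper semicontinuity, $\int\log\|s\|\,d\mu\geq-nM$ for every nonzero $s\in H^0(\cS,L^n)$. This lattice has rank $\gg n^d$, and its restriction to $W$ spans a space of dimension $O(n^{d-1})$. By the box principle there is $\gamma>0$ with the following property. For each large $n$ and all large $N$, some $s\neq0$ has $\sup\|s\|\ll_n N$ and $\sup_W\|s\|\ll_nN^{1-\gamma n}$. Letting $N\to\infty$ gives $\gamma n\,\mu(W)\leq1$, and $n$ is arbitrary.
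\end{proof}

\begin{lemma}\label{lem-curves}
Let $\ov F$ be a smooth hermitian $\Q$-line bundle on a projective model of $S$. Suppose that $\ov F|_T\cdot\ov L\geq0$ for every curve $T$ and every nef adelic divisor $\ov L$ of positive degree on its completion. Then $\liminf h_{\ov F}\geq0$ along every generic sequence of bounded height.
\end{lemma}
\begin{proof}
By \cite[Theorem 6.4]{Ik}, $\ov F$ is pseudo-effective if $\ov F\cdot\ov L^d\geq0$ for every ample hermitian line bundle $\ov L$ on every normal, generically smooth model dominating the given one. The arithmetic Demailly approximation theorem \cite{QY} gives sections $s_i$ of $L^{n_i}$ with $\frac1{n_i}\log\|s_i\|\to0$ in $L^1$, whose divisors are generically smooth, have no vertical component, and contain no component of the boundary of $S$. Hence
\[\ov F\cdot\ov L^d=\lim\tfrac1{n_i}\,\ov F\cdot\ov L^{d-1}\cdot\dv(s_i).\]
Normalizing the components and repeating, we reach curves, so $\ov F$ is pseudo-effective. Then $\ov F+\eta\ov L$ is big for ample $\ov L$ and all $\eta>0$, so its height is nonnegative on a dense open set.
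\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\hh(Z_{x_i})\to0$ along a generic sequence. By Lemma \ref{lem-ht} it has bounded height. Passing to a subsequence, the Galois orbits converge to a measure $\mu$. By Lemmas \ref{lem-rigid} and \ref{lem-measure}, the open set of rigid points has positive mass. So there are a compact set $K$ of rigid points, a smooth conjugation-invariant function $\psi\geq0$ supported on $K$ and its conjugate, and a number $\eta$ with $0<\eta<\int\psi\,d\mu$.

Let $T$ be a curve and $0<t\leq1$. Adding $t(\eta-\psi)$ to the archimedean Green function and using Proposition \ref{prop-nef}, we get
\begin{align*}
\big(\ov D_T+t(\eta-\psi)\big)^2&=\ov D_T^2+2t\eta\deg D_T-2t\int_T\lambda\,dd^c\psi-t^2\int_Td\psi\wedge d^c\psi\\
&\geq I_T+2t\eta\deg D_T-tM_1\area_T(K),
\end{align*}
with $M_1$ independent of $T$ and $t$. By Lemma \ref{lem-area}, $M_1\area_T(K)\leq M_2I_T+\eta\deg D_T$. Fix $t\leq1/M_2$. The self-intersection is then nonnegative for \emph{every} $T$.

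If $\deg D_T>0$, the arithmetic Hodge index theorem (see \cite{YZ}) shows that $\ov D_T+t(\eta-\psi)$ has nonnegative intersection with every nef divisor of positive degree. If $\deg D_T=0$, then $I_T=0$ and $\area_T(K)=0$. So $\psi$ vanishes on $T$, and the same holds by effectivity. As $\ov D_\epsilon|_T-\ov D_T$ is effective, Lemma \ref{lem-curves} applies to $\ov F=\ov D_\epsilon+t(\eta-\psi)$ for every $\epsilon$. It gives
\[0\leq\liminf h_{\ov F}(x_i)\leq\epsilon\sup_ih_{\ov\cY}(x_i)+t\Big(\eta-\int\psi\,d\mu\Big),\]
which is false for small $\epsilon$.

There are only countably many subvarieties over $\Qb$, so $\hh(Z_s)$ has a positive lower bound on a dense open set. With Lemma \ref{lem-ht}, we get $\hh(Z_s)\geq\epsilon_Z(1+h(s))$ on a dense open set $U_Z$.

Finally we let $Z$ vary. The height is a seminorm, so Corollary \ref{cor-approx} gives $\hh(Z'_s-Z_s)\ll\|Z'-Z\|(1+h(s))$ on $\Lambda$. The lower bound therefore holds on the same $U_Z$, with $\epsilon_Z/2$, for all $Z'$ near $Z$. We conclude by compactness of the unit sphere of $\Lambda$.
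\end{proof}

\subsection{Proofs of the theorems in the introduction}\label{S-general}

\begin{proof}[Proof of Theorem \ref{thm-bog}]
We argue by induction on $d$. Suppose that $\{\hh(Z_s)<\epsilon\}$ is Zariski dense for every $\epsilon>0$. After a generically finite base change, $V_{\rm alg}$ is spanned by classes of families of curves, and its dual by line bundles $L_\alpha$. The products $Z\cdot L_\alpha$ are units $u_\alpha$ on $S$, and by (F2) we have $\langle\delta(Z_s),\alpha\rangle=-\log|u_\alpha(s)|$ at every place. Subtracting a decomposable cycle with rational coefficients, we can make all the $u_\alpha$ trivial. This replaces each $\delta(Z_s)$ by an orthogonal projection, so it does not increase the height. Now $[\nu_Z]$ has no component in $V_{\rm alg}$.

By Theorem \ref{main}, $Z$ is degenerate. For $d=1$ this contradicts the assumption that $Z$ is transcendental. Let $d\geq2$. The curves in $S$ fall into countably many families over $\Qb$ with topologically locally trivial normalizations. So there is such a family $\mathcal T\to S_0$, with $\mathcal T\to S$ dominant and generically finite, on whose members $T$ the class $[\nu_Z]$ vanishes modulo $V_u$. Being rational, it vanishes in $H^1(T,V)$. By the theorem of the fixed part $\delta$ is flat on $T$, so $\lambda$ is bounded and $D_T=0$. By Proposition \ref{prop-nef}, $\hh$ is constant on each member defined over $\Qb$.

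The members of height $<\epsilon$ are thus Zariski dense in $S_0$. They cut out a Zariski dense subset of a general hyperplane section $S'\subset S$. But $\pi_1(S')\to\pi_1(S)$ is surjective, so $Z|_{S'}$ is transcendental. This contradicts the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-tors} and \ref{thm-spec}]
The inequality in Theorem \ref{thm-spec} follows from Theorem \ref{main} and Lemma \ref{lem-nondeg}. If a family of cycles over $\Qb$ is torsion at a complex point $s$, we can spread out the relation. The family is then torsion at a Zariski dense set of $\Qb$-points of the $\Qb$-Zariski closure of $s$, and these have height zero. This gives the last assertion of Theorem \ref{thm-spec}, and deduces Theorem \ref{thm-tors} for families over $\Qb$ from Theorem \ref{thm-bog}. Any complex family is pulled back from a family over $\Qb$ by a map with $\Qb$-Zariski dense image, and the latter family is transcendental if the former is.
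\end{proof}

\section{Applications}

\subsection{The isolated torsion points}
The next statement is the finiteness expected in \cite{KT}, for the torsion locus of the cycle.

\begin{corollary}
Assume that the moduli map of $\cA\to S$ is quasi-finite, that $H$ is $\Q$-almost simple and that $V_{\rm tr}^H=0$. Let $\nu_{\rm tr}$ be the projection of $\nu_Z$ to $V_{\rm tr}$. Then every irreducible component of the Zariski closure of $\{s: Z_s\text{ is torsion}\}$ is a point, or lies in the Hodge locus of $\cA$, or lies in a positive-dimensional component of the torsion locus of $\nu_{\rm tr}$. In particular, outside these two loci $Z_s$ is torsion for only finitely many $s$.
\end{corollary}
\begin{proof}
Let $W$ be a positive-dimensional component which is not in the Hodge locus. By \cite{An} its connected monodromy group is $H$, and its transcendental variation is $V_{\rm tr}|_W$. By Theorem \ref{thm-tors}, $\nu_{\rm tr}$ is topologically trivial on the smooth locus of $W$. As there is no fixed part, $\nu_{\rm tr}$ is torsion on $W$.
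\end{proof}

\subsection{Other families of varieties}
Multiplication by $\theta^{g-2}$ maps $\CH^2(\cA,1)$ to $\CH^g(\cA,1)$ and is an isomorphism on the underlying variations. So Theorem \ref{thm-tors} and the independence in Theorem \ref{thm-spec} hold for $\CH^2(\cA,1)$ as well.

For a smooth projective family $\mathcal X\to S$ of relative dimension $n$, we can push cycles in $\CH^n(\mathcal X,1)$ to the Albanese scheme after a generically finite base change. Theorem \ref{thm-tors} therefore holds whenever the transcendental part of $H_2(\mathcal X_s)$ injects into the homology of the Albanese variety. This covers all families of products of curves.

\subsection{The Collino cycles}\label{S-collino}
Let $C$ be the hyperelliptic curve $y^2=\prod_{i=1}^{2g+2}(x-a_i)$, with involution $\iota$, and let $\pi\colon C\to\mathrm{Jac}(C)$ send $P$ to $P-\iota P$. For $n\in\Z^{2g+2}$ with $\sum n_i=0$, put
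\[Z(n)=\Big(C,\ \pi,\ \prod(x-a_i)^{n_i}\Big).\]
This is a cycle, as $\pi$ sends every Weierstrass point to $0$. Modulo the decomposable cycles $(C,\pi,u)$ with $u$ constant, the $Z(n)$ have the same rational span as the images of Collino's cycles \cite{Co} under multiplication by $2$. Their topological invariants are studied in \cite{LW}.

\begin{corollary}
For every $g\geq2$ there is a dense Zariski open set of complex hyperelliptic curves of genus $g$ for each of which the $Z(n)$ span a group of rank $2g+1$ modulo the cycles $(C,\pi,u)$, $u\in\C^\times$.
\end{corollary}
\begin{proof}
Take $S=\mathcal M_{0,2g+2}$. The moduli map is quasi-finite, $H=\mathrm{Sp}_{2g}$, and $V^H$ is the line of the polarization. Multiply the function in $Z(n)$ by an element of $\mathcal O(S)^\times\otimes\Q$ so that $Z(n)\cdot\theta=1$. Then $\delta$ is replaced by its traceless part, and it suffices to show that these normalized cycles are nonzero on a common open set for all $n\ne0$. By Theorem \ref{thm-spec}, we need only show that the class of $Z(n)$ in $H^1(S,V/V^H)$ is nonzero.

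If it vanishes, then so does the real regulator of the normalized cycle. By Lemma \ref{lem-asymp}(ii), the value $\rho$ for the original cycle is then a scalar at every boundary point of every curve. Let $a_i-a_j=q$ tend to zero. The graph $\Gamma$ has a vertex of genus $g-1$ with $\varphi=0$, joined by two equal edges to a rational vertex with $\varphi=n_i+n_j$. Since $\pi\pi^\dagger=4$, formula \eqref{eq-delta} gives $\rho=(0,\,2(n_i+n_j))$. Hence $n_i+n_j=0$ for all $i\neq j$, and $n=0$.
\end{proof}

\begin{remark}
For $g=2$ these five classes have real regulators in a space of dimension three. Their independence at a given curve thus cannot be seen from its real regulator at a single embedding.
\end{remark}

\end{document}
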